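# Sharp Alexandrov–Fenchel inequalities without star-shapedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp Alexandrov–Fenchel inequality between $\int\sigma_k$ and $\int\sigma_{k-1}$ for every $(k+1)$-convex Euclidean domain. This gives the optimal constant in the theorem of Chang and Wang. We also prove the sharp inequality between $\int\sigma_k$ and volume for every $k$-convex domain, which Trudinger stated in 1994. No star-shapedness, symmetry or topological condition is assumed.

## 1. Introduction

Let $N=n+1$. A *domain* is a bounded open subset of $\mathbb R^N$ with smooth boundary, not necessarily connected. Let $S_j$ be the $j$-th elementary symmetric function, and let $\sigma_j$ be its normalization with $\sigma_j(1,\dots,1)=1$. Put
$$\Gamma_j=\{S_1>0,\dots,S_j>0\},\qquad \sigma_j^+=\sigma_j\mathbf 1_{\Gamma_j}.$$
A domain is *$j$-convex* if its principal curvatures $\kappa$ lie in $\overline\Gamma_j$, and *strictly $j$-convex* if they lie in $\Gamma_j$. Define
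$$I_j=\int_{\partial\Omega}\sigma_j,\qquad I_{-1}=N|\Omega|,\qquad R_j=\big(I_j/|\mathbb S^n|\big)^{1/(n-j)}\quad(-1\le j\le n-1).$$

The central problem behind the monotone quantities of Guan–Li [GL] and Kwong–Miao [KM] is whether every $k$-convex domain satisfies the Alexandrov–Fenchel inequalities
$$R_{-1}\le R_0\le\dots\le R_k. \tag{1.1}$$
Trudinger [Tr] stated this, but his proof is incomplete. To my knowledge, the best previous results are the following.

* Guan and Li [GL] proved (1.1) for star-shaped domains, and Li [Li] for spiral-star-shaped domains. Sheng and Wang [SW] treated a class of axisymmetric hypersurfaces.
* For general $(k+1)$-convex domains, Chang and Wang [CW1] proved $R_{k-1}\le CR_k$ with a non-sharp constant. In that class the sharp volume bound $R_{-1}\le R_k$ is due to Chang–Wang [CW2] and Qiu [Qi].
* For $k=1$, the volume bound and the outward-minimizing case are known (Huisken; see [FS, AFM]).
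* The case $n=2$ was recently settled [LL2, FM]. Li and Li [LL1] proved $R_{n-2}\le R_{n-1}$ for $(n-1)$-convex spheres.

**Theorem A.** *Let $1\le k\le n-1$. Every $(k+1)$-convex domain satisfies $R_{k-1}\le R_k$, with equality only for a ball.*

**Theorem B.** *Let $1\le k\le n-1$, let $\Omega$ be any domain, and let $\varepsilon>0$. There is a strictly $(k+1)$-convex domain $\Omega'\supset\overline\Omega$ with*
$$\int_{\partial\Omega'}\sigma_k\le\int_{\partial\Omega}\sigma_k^++\varepsilon .$$

**Corollary C.** *Let $1\le k\le n-1$.*

1. *Every domain satisfies $\int_{\partial\Omega}\sigma_k^+\ge|\mathbb S^n|R_{-1}^{\,n-k}$, with equality only for a ball.*
2. *Every outward-minimizing domain satisfies $\int_{\partial\Omega}\sigma_k^+\ge|\mathbb S^n|R_0^{\,n-k}$.*
3. *Suppose $\Omega=\{u<0\}$, where $u\in C^\infty(\mathbb R^N)$, $D^2u\in\overline\Gamma_{k+1}$, and $0$ is a regular value. Then (1.1) holds.*

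In particular, **every $k$-convex domain satisfies**
$$R_{-1}\le R_0\le\dots\le R_{k-1}\qquad\text{and}\qquad R_{-1}\le R_k .$$
I do not prove the remaining link $R_{k-1}\le R_k$ for arbitrary $k$-convex domains. Part 3 gives it for a class containing the strictly $k$-convex domains of [GL] and [Li]: for these, take $u$ to be a high power of the (spiral) gauge function, flattened near the origin, minus a constant.

Theorem A also combines with [KM, Theorem 2]. If $\Omega$ is strictly $k$-convex and $r$ is the distance to any point, we get the sharp weighted inequalities
$$\int_{\partial\Omega}\sigma_kr^p\ge|\mathbb S^n|R_l^{\,n-k+p}\qquad(p=1,\dots,k,\ \ -1\le l\le k-p).$$

**Method and credit.** Theorem B uses curvature equations for graphs in one more dimension, as in [Tr], with an exponential penalization borrowed from Berman [Be].

For Theorem A we minimize the deficit and estimate the Gauss image of the minimizer, in the spirit of Almgren [Al]. Wei and Zhang [WZ] recently carried out such an argument for *convex* bodies in hyperbolic space. Three devices used below appear in their work: testing with the curvature quotient on normal cones, using the Dinew–Lu inequality, and restricting to the span of a minimizer. The nonconvex setting needs four new ingredients:

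* a compact class of nonconvex sets on which the curvature integrals stay continuous through changes of topology (Lemma 4);
* the exclusion of singular extreme points (Lemma 5);
* variations that stay in the class (Lemma 6);
* a Maclaurin inequality for curvature measures that needs no positivity beyond order $k+1$ (Lemma 8).

Throughout, $m=n-k$.

## 2. Preliminaries

We apply $S_j$ and $\Gamma_j$ to symmetric forms through their eigenvalues, and write $M-s$ for $M-s\,\mathrm{Id}$. The following facts are standard.

**(G1)** $\Gamma_j$ is an open convex cone, stable under adding nonnegative forms. The polarization of $S_j$ is nonnegative on $\overline\Gamma_j$. The quotient $S_j/S_{j-1}$ extends to a continuous, concave, monotone function on $\overline\Gamma_j$ that vanishes on $\partial\Gamma_j$.

**(G2)** If $M\in\Gamma_{j+1}$, then $M|_{e^\perp}\in\Gamma_j$. If $M|_{e^\perp}\in\Gamma_j$, then $M+T\,e\otimes e\in\Gamma_{j+1}$ for large $T$, locally uniformly in $(M,e)$.

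A locally semiconvex function is *$j$-convex* if its Alexandrov Hessian lies in $\overline\Gamma_j$ almost everywhere. Its mollifications are then $j$-convex. By (G2), a strictly $j$-convex domain has a smooth defining function whose Hessian lies in $\Gamma_{j+1}$ near the closure of the domain.

**(S)** If $w$ is semiconvex, the graph $\{(x,p):p\in\partial w(x)\}$ is an oriented Lipschitz manifold, locally parametrized by $x+cp$ for small $c>0$. Under mollification these parametrizations converge uniformly with bounded Lipschitz constants. Hence integrals of compactly supported smooth forms over the graphs converge.

For smooth $v$ put
$$Y_v=\frac{Dv}{\sqrt{1+|Dv|^2}},\qquad \mathcal S_j[v]=N\sigma_{j+1}(DY_v).$$
The eigenvalues of $DY_v$ are the principal curvatures of the graph of $v$. The operator $\mathcal S_j$ is a divergence, and for a relatively compact regular sublevel set $G$ of $v$,
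$$\int_G\mathcal S_j[v]=\int_{\partial G}|Y_v|^{j+1}\sigma_j. \tag{2.1}$$
Expanding in principal minors gives
$$(1+|Dv|^2)^{i/2}S_i(DY_v)=(1-|Y_v|^2)\,S_i(D^2v)+|Y_v|^2\,S_i(D^2v|_{Dv^\perp}). \tag{2.2}$$

**Lemma 1.** *Let $0\le j\le n-1$ and let $G$ be a strictly $(j+1)$-convex domain. Let $u$ be smooth and $(j+2)$-convex near $\overline G$, with regular value $0$. Then $\int_{G\cap\{u=0\}}\sigma_j\le I_j(G)$.*

*Proof.* If $v$ is smooth and $(j+2)$-convex, then $\mathcal S_j[Tv]\ge0$ for $T>0$, by (2.2). Letting $T\to\infty$ in (2.1) shows that $I_j(\{v<t\})$ is nondecreasing along relatively compact regular sublevel sets.

Let $g$ be a $(j+2)$-convex defining function of $G$. Let $\zeta\ge0$ be smooth and convex, vanishing exactly on $(-\infty,0]$. Apply the monotonicity to $v=u+L\zeta(g)$ on $\{g<2c\}$, comparing regular levels tending to $0$ with the level $L\zeta(c)$. The latter converges smoothly to $\{g=c\}$ as $L\to\infty$. Finally let $c\downarrow0$. ∎

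## 3. Proof of Theorem B

Write $\mathcal S=\mathcal S_k$. Call a smooth function *admissible* if the curvatures of its graph lie in $\Gamma_{k+1}$. We use the following existence theorem [CNS, LT].

**(D)** Let $\psi(x,z)$ be smooth and positive on $\overline B_r\times\mathbb R$, with $\psi_z\ge0$ and $\psi(\cdot,0)<mr^{-k-1}$ on $\partial B_r$. Suppose a smooth admissible $\underline w$ on $\overline B_r$ vanishes on $\partial B_r$ and satisfies $\mathcal S[\underline w]\ge\psi(x,\underline w)$. Then $\mathcal S[w]=\psi(x,w)$ has an admissible solution $w\in C^\infty(B_r)\cap C(\overline B_r)$ with zero boundary values and $w\ge\underline w$.

**Lemma 2 (gluing).** *Let $v,w$ be admissible near a compact set. After changing $v$ by an arbitrarily small constant, there is for every small $\eta>0$ an admissible function on that set which is within $\eta$ of $\max(v,w)$ and equals it where $|v-w|\ge\eta$.*

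*Proof.* Make $0$ a regular value of $v-w$. Take a smooth $\chi$ with $\chi(t)=t_+$ for $|t|\ge1$ and $\chi''>0$ on $(-1,1)$. Put $\tilde w=w+\eta\chi((v-w)/\eta)$, $e=D(v-w)$ and $a=\chi'$. Then
$$D\tilde w=Dw+ae,\qquad D^2\tilde w=(1-a)D^2w+aD^2v+\eta^{-1}\chi''\,e\otimes e .$$
We need $D^2\tilde w\in\Gamma_{k+1}$ relative to the metric $\mathrm{Id}+D\tilde w\otimes D\tilde w$. For $a$ near $0$ or $1$ this follows from openness, uniformly in $\eta$. On $e^\perp$ the metric does not depend on $a$, so $D^2\tilde w|_{e^\perp}\in\Gamma_k$ for all $a$. For the remaining values of $a$ the coefficient $\eta^{-1}\chi''$ is large, and (G2) applies. ∎

**Step 1: deep admissible graphs of controlled mass.** Let $d$ be the signed distance to $\partial\Omega$, positive outside. Let $\zeta$ be smooth, equal to $-1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $\zeta'$ first increasing and then decreasing. Put $f=L\zeta(d/\delta)$.

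The graph of $f$ has curvatures $(y\kappa^d,y')$. Here $y(d)=|Y_f|\in[0,1)$, and $\kappa^d$ denotes the curvatures of the parallel hypersurface. Where $f$ is admissible, (G2) gives $\kappa^d\in\Gamma_k$, and so
$$\mathcal S[f]\le\big((y^{k+1})'\big)_+\,\sigma_k^+(\kappa^d)+C(\Omega).$$
Since $\sigma_k^+$ is continuous, we can fix $\delta>0$, independent of $L$, such that
$$\int N\sigma_{k+1}^+(DY_f)<\int_{\partial\Omega}\sigma_k^++\varepsilon=:M_0 .$$

Fix $r_0>\delta$ with $\{d\le2\delta\}\subset B_{r_0}$. A radial function with $Y=y(r)x/r$, $y>0$, has $\mathcal S=r^{-n}(r^my^{k+1})'$, and is admissible when this is positive. Choose a smooth $y_0$ that is linear near $0$, increases from $0$ to $1$ on $[0,2r_0]$, and then decreases strictly but so slowly that $(r^my_0^{k+1})'>0$ on $(0,4r_0]$.

Let $\underline w$ correspond to $y=\theta y_0$ and vanish on $\partial B_{4r_0}$. For $\theta<1$ close to $1$ we have $\underline w\le-L-1$ on $B_{r_0}$, because $\int(1-y_0^2)^{-1/2}$ diverges at $2r_0$. Outside $B_{3r_0}$ we have $\underline w\ge-C_0$, with $C_0$ independent of $L$.

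Choose a smooth positive $\phi\ge N\sigma^+_{k+1}(DY_f)$ on $\overline B_{4r_0}$ with $\int\phi\le M_0$, very small outside $B_{r_0}$. For large $b$, the function $\underline w$ is a subsolution of
$$\mathcal S[w]=\phi\,e^{b(w-f)} .$$
Let $w=w_L$ be the solution given by (D). At a positive maximum of $w-f$, the function $f$ would be admissible with $\mathcal S[f]\ge\mathcal S[w]>\phi$, which is impossible. Thus $w\le f\le0$, and
$$w\le-L\ \text{ on }\{d\le\delta\},\qquad w\ge-C_0\ \text{ outside }B_{3r_0},\qquad\int\mathcal S[w]\le M_0. \tag{3.1}$$

**Step 2: a limiting cylinder.** Extend $w$ by zero. For $-L<t<-C_0$, the functions $d_t=\operatorname{dist}(\cdot,\{w\ge t\})$ are $1$-Lipschitz, supported in $\overline B_{3r_0}$, and nondecreasing in $t$. Apply the pigeonhole principle to $\int d_t$. Along a sequence $L\to\infty$ we obtain levels $a_L<b_L$ with $b_L-a_L\to\infty$ such that $d_{a_L}$ and $d_{b_L}$ converge uniformly to the same function $d_\infty$. By (3.1), $d_\infty\ge\delta$ on $\overline\Omega$.

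Let $c_L=(a_L+b_L)/2$, and let $\mathcal D(x,z)$ be the distance in $\mathbb R^{N+1}$ from $(x,c_L+z)$ to the subgraph of $w$. For bounded $z$ and large $L$ we have $d_{a_L}\le\mathcal D\le d_{b_L}$. So $\mathcal D(x,z)\to d_\infty(x)$ locally uniformly.

We claim that, in this range, $\mathcal D^{-N}$ is $(k+2)$-convex where $\mathcal D>0$. It is locally semiconvex. Off the cut locus, which is a null set, its Hessian is a positive multiple of
$$\big(\tilde\kappa,\ (N+1)/\mathcal D\big),\qquad\tilde\kappa_i=\kappa_i/(1-\mathcal D\kappa_i),$$
where $\kappa\in\Gamma_{k+1}$ is the curvature vector of the graph at the nearest point. Put $P(s)=\prod_i(1+s\tilde\kappa_i)$. The polynomial
$$P^{(k+1)}(s)=(k+1)!\,P(s)\,S_{k+1}\big(\tilde\kappa/(1+s\tilde\kappa)\big)$$
has only real roots. It has none in $[0,\mathcal D]$, because $\tilde\kappa/(1+s\tilde\kappa)\ge\kappa$ there. Its logarithmic derivative at $0$ therefore satisfies
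$$(k+2)\,S_{k+2}(\tilde\kappa)/S_{k+1}(\tilde\kappa)\ge-N/\mathcal D .$$
Together with $\tilde\kappa\in\Gamma_{k+1}$, this proves the claim.

Passing to the limit, the mollifications of $d_\infty^{-N}$ are $(k+2)$-convex. Let $G=\{d_\infty>\delta/8\}$. Mollify, add a small multiple of $|x|^2$, and subtract a regular value close to $(3\delta/4)^{-N}$. We obtain a smooth $u$ with $D^2u\in\Gamma_{k+2}$ near $\overline G$ and
$$\overline\Omega\subset\Omega':=\{u<0\}\Subset\{d_\infty>\delta/2\}.$$
By (G2), $\Omega'$ is strictly $(k+1)$-convex.

**Step 3: comparison.** Fix $T>0$. The function $Tu$ is admissible by (2.2). For large $L$, Step 2 and compactness provide finitely many vectors $y_i$ with $|y_i|<\delta/4$ such that $\hat w=\max_iw(\cdot+y_i)$ satisfies
$$\hat w>b_L-1\ \text{ on }\partial G,\qquad \hat w<a_L\ \text{ on }\overline{\Omega'} .$$
Let $v=\max(\hat w,Tu+c_L)$ on $G$, and $v=\hat w$ on $\overline B_{3r_0}\setminus G$. For large $L$ we have $v\le0$, $v=\hat w$ near $\partial G$, and $v=Tu+c_L$ on $\Omega'$.

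Hence $\max(w,v-C_0-1)$ equals $w$ near $\partial B_{3r_0}$ and equals $Tu+\text{const}$ on $\Omega'$. Apply Lemma 2 to each of the maxima involved. This gives an admissible $\tilde w$ with the same two properties. Since $\mathcal S$ is a divergence,
$$\int_{\partial\Omega'}|Y_{Tu}|^{k+1}\sigma_k=\int_{\Omega'}\mathcal S[Tu]\le\int_{B_{3r_0}}\mathcal S[\tilde w]=\int_{B_{3r_0}}\mathcal S[w]\le M_0 .$$
Letting $T\to\infty$ proves Theorem B. ∎

## 4. A compact class of nonconvex sets

In Sections 4–6, $\Omega$ is strictly $(k+1)$-convex. Fix a smooth defining function $g$ on $\mathbb R^N$, with bounded derivatives, such that $D^2g\in\Gamma_{k+2}$ near $\overline\Omega$. Put
$$X(x)=(x,-g(x)),\qquad\rho_x(y)=g(y)-g(x)-Dg(x)\cdot(y-x).$$

Fix a ball $B\supset\overline\Omega$ and $H>\max(-g)$. Let $\mathfrak K$ be the family of nonempty compact convex sets $K\subset\overline B\times[0,H]$ such that $(x,z)\in K$ implies $(x,H)\in K$. It is compact in the Hausdorff metric. Our competitors are the sets
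$$E=E_K=X^{-1}(K)\subset\overline\Omega .$$
This class contains $\overline\Omega$. It is stable under nonempty intersection with any family of sets $\{ag+P\le0\}$, where $a\ge0$ and $P$ is convex.

For $x\in E$, each outer normal of $K$ at $X(x)$ has the form $(\eta,-a)$ with $a\ge0$. Setting $\xi=\eta+aDg(x)$, we have
$$\xi\cdot(y-x)+a\rho_x(y)\le0\qquad\text{for all }y\in E. \tag{4.1}$$
Call $x$ *degenerate* if some nonzero normal gives $\xi=0$; in that case $a>0$. The degenerate points form a compact set $\Delta=\Delta_K$.

**Lemma 3.** *Let $K_i\to K$ and $x_0\in E_K\setminus\Delta_K$. Near $x_0$, for large $i$, the sets $E_{K_i}$ have no degenerate points, have uniformly positive reach, and converge to $E_K$. Their normal vectors are exactly the vectors $\xi$ above, and (4.1) holds with $a\le C|\xi|$.*

*Proof.* Limits of normals of $K_i$ are normals of $K$. Hence $|\eta+aDg(y)|\ge c>0$ whenever $y$ is near $x_0$ and $(\eta,-a)$ is a unit normal of $K_i$ near $X(x_0)$. The gradient of $\operatorname{dist}(X(y),K_i)$ off $E_{K_i}$ is such a vector. Gradient descent therefore gives
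$$\operatorname{dist}(y,E_{K_i})\le c^{-1}\operatorname{dist}(X(y),K_i).$$
This implies the convergence of the sets. Comparing the subdifferentials of the two sides at points of $E_{K_i}$ gives the description of the normals. Then (4.1) gives the bound on the reach. ∎

**Curvature measures.** We use the theory of sets of positive reach [Fe, RZ] on $E\setminus\Delta$. Let $\operatorname{Nor}_x$ be the normal cone at $x$. Let $\mathcal N$ be the unit normal bundle, an oriented Lipschitz $n$-manifold, and let $\pi$ be the nearest point map.

Call $(x,\xi)\in\mathcal N$ *good* if $\pi$ is differentiable at $x+t\xi$ for small $t>0$ and $\xi$ lies in the relative interior of $\operatorname{Nor}_x$. Almost every point of $\mathcal N$ is good. For the second condition we use Larman's theorem [La, DrL]: the union of the relative boundaries of the subdifferentials of a convex function is Lebesgue null. Apply it to the Legendre transform of
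$$F(y)=\max_{x\in E}\big(x\cdot y-\tfrac12|x|^2\big),$$
whose subdifferential at $x$ agrees with $x+\operatorname{Nor}_x$ near $x$.

At a good point, $D\pi(x+t\xi)=(1+tA)^{-1}\oplus0$, where $A$ has eigenvalues $\kappa_i\in(-\infty,\infty]$ on $\xi^\perp$. If $\iota$ of them are infinite, "$\kappa\in\Gamma_j$" means that the finite ones lie in $\Gamma_{j-\iota}$ (no condition if $\iota\ge j$). Put
$$dS=\prod_i(1+\kappa_i^2)^{-1/2}\,d\mathcal H^n,\qquad d\Theta_j=\sigma_j(\kappa)\,dS,$$
where products with $dS$ are read as limits when some $\kappa_i=\infty$.

The measure $\Theta_j$ is given by integrating over $\mathcal N$ a smooth form $\omega_j$ on $\mathbb R^N\times\mathbb S^n$, and
$$d\omega_j=(n-j)\,(\xi\cdot dx)\wedge\omega_{j+1}. \tag{4.2}$$
These measures converge locally weakly in the situation of Lemma 3. For $Z\subset\mathbb R^N$, we write $\Theta_j(Z)$ for the mass above $Z$.

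For $\xi\in\operatorname{Nor}_x$, let $\mathcal J(\xi)$ be the set of symmetric forms $M$ on $\mathbb R^N$ such that
$$\xi\cdot z+\tfrac12M(z,z)\le o(|z|^2)\qquad(z\in E-x).$$
At a good point, let $V_\xi$ be the span of the principal directions with finite curvature. Then
$$\mathcal J(\xi)=\{M:\ M\le A\text{ on }V_\xi\}. \tag{4.3}$$
To see this, note that $DF=\pi$. The second order expansion of $F$ at $y=x+t\xi$ reads
$$t\,\xi\cdot z-\tfrac12|z|^2+z\cdot\eta\le\tfrac12D\pi(\eta,\eta)+o(|\eta|^2),$$
with equality when $x+z=\pi(y+\eta)$. The equality case gives "$\subset$". Choosing $\eta=(D\pi+\delta)^{-1}z$ with $\delta$ arbitrarily small gives "$\supset$".

By (4.1), (4.3) and (G2), we have $\kappa\in\overline\Gamma_{k+1}$. Hence $\Theta_j\ge0$ for $j\le k+1$. Define $I_j(K)=\Theta_j(E\setminus\Delta)$.

**Lemma 4.** *$I_k$ and $I_{k-1}$ are finite and continuous on $\mathfrak K$, and depend only on $E_K$.*

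*Proof.* For $x,y\in\Delta$, (4.1) gives $\rho_x(y)\le0$. The form $D^2g$ has at least $k+2$ positive eigenvalues. So $\Delta$ lies locally in a Lipschitz graph of dimension at most $N-k-2=m-1$, and $\mathcal H^m(\Delta)=0$.

Call $K$ *smooth* if it is cut out of $\overline B\times[0,H]$ by $z\ge v(x)$, where $v\ge0$ is smooth and convex and $0$ is a regular value of $g+v$. Such $K$ are dense, by Sard's theorem. For them, Lemma 1 gives
$$\Theta_j(B_r(x))\le|\mathbb S^n|\,r^{n-j}\qquad(j=k-1,k)$$
for all $r$ below a constant depending only on $g$. By Lemma 3 the same bound holds for every $K$.

Given $K$, cover $\Delta_K$ by finitely many balls with $\sum r^m$ small. These balls carry little mass for every member of $\mathfrak K$. Outside them Lemma 3 applies. This proves finiteness and continuity. The bound also shows that $\Theta_k$ and $\Theta_{k-1}$ do not charge $\mathcal H^m$-null sets, which gives the last assertion. ∎

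## 5. A minimizer of the deficit

Fix $\varepsilon>0$ and put
$$J=\frac{|\mathbb S^n|}{m+1}R_k^{m+1}+\frac\varepsilon mI_k-\frac1{m+1}I_{k-1}.$$
Then
$$dJ=(R_k+\varepsilon)\frac{dI_k}m-\frac{dI_{k-1}}{m+1}. \tag{5.1}$$
We will show that $J\ge0$ on $\mathfrak K$. Suppose not. Among the minimizers choose $K$ of least mean width, so that no proper subset of $K$ is a minimizer. Let $E=E_K$, and let $h$ be the support function of $E$.

**Lemma 5.** *For almost every $\xi\in\mathbb S^n$, the point $x=x(\xi)=Dh(\xi)$ has the following properties.*

* *For some $c>0$, $\xi\cdot(y-x)\le-c|y-x|^2$ on $E$.*
* *The form $Q=D^2h(\xi)|_{\xi^\perp}$ has rank at least $m$.*
* *$x\notin\Delta$.*

*Proof.* Let $h$ be twice differentiable at $\xi$, and fix $\delta>0$. For $z\in E-x$ and small $\eta\perp\xi$ we have $z\cdot(\xi+\eta)\le\frac12(Q+\delta)(\eta,\eta)$. Choose $\eta=(Q+\delta)^{-1}z'$, where $z'$ is the projection of $z$ to $\xi^\perp$. It follows that $z\cdot\xi+P_0(z)<0$ for small nonzero $z\in E-x$, where
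$$P_0(z)=\tfrac14(Q+\delta)^{-1}(z',z')+\delta^{-1}(z\cdot\xi)^2 .$$
Since the support point is unique, the first property follows. Moreover, for small $\gamma>0$ the smooth convex function
$$P(x+z)=z\cdot\xi+\sqrt{\gamma^2+2\gamma P_0(z)}-\gamma$$
vanishes at $x$ and is negative on $E\setminus\{x\}$.

Suppose $\operatorname{rank}Q<m$, so that $\dim\ker Q\ge k+1$. Given $T$, choose $\delta$ so small that the level sets of $P$ near $x$ have second fundamental form $A_1$ with $A_1-T\in\Gamma_{k+1}$. Since $J(K)<0$, the set $E$ is not a point. Choose $t_0>0$ such that $E\cap\{P\ge-2t_0\}$ lies in that neighbourhood of $x$ and is not all of $E$.

Take smooth $K_i\to K$. Take linear perturbations $P_i\to P$ that are Morse functions on $\partial E_{K_i}$. Consider the sets $E_{K_i}\cap\{P_i\le-t\}$ for $t\le t_0$. By Lemma 4, $J$ is continuous along this family. Except at finitely many times, the boundary consists of two smooth faces meeting transversally. By (4.2),
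$$\frac{dI_j}{dt}=-(n-j)\int\beta\,d\Theta_{j+1},$$
where $\beta$ is the inward normal speed.

On the old face $\beta=0$. On the new face $\sigma_{k+1}\ge T\sigma_k$, by (G1). At an edge point with exterior angle $\theta\in(0,\pi)$, let $\nu_1,\nu_2$ be the normals of the new and old faces. The unit normals there are $a\nu_1+b\nu_2$, with
$$a=\frac{\sin(\theta-\varphi)}{\sin\theta},\qquad b=\frac{\sin\varphi}{\sin\theta},\qquad0\le\varphi\le\theta .$$
On the edge, $\beta=a/|DP_i|$ and
$$d\Theta_j=\tbinom nj^{-1}S_{j-1}(aA_1+bA_2)\,d\varphi\,d\mathcal H^{n-1},$$
where both second fundamental forms are restricted to the edge.

By (G1) and (G2), $S_k(aA_1+bA_2)\ge caT\,S_{k-1}(aA_1+bA_2)$, and the last factor is a polynomial in $a,b$ with nonnegative coefficients. Also
$$\int_0^\theta a^{i+1}b^j\,d\varphi\ge c\int_0^\theta a^ib^j\,d\varphi$$
uniformly in $\theta$, because $\int_0^\theta\sin^i(\theta-\varphi)\sin^j\varphi\,d\varphi\asymp\theta^{i+j+1}$ and $\sin\theta\le\theta$. Altogether,
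$$\int\beta\,d\Theta_{k+1}\ge c(n)\,T\int\beta\,d\Theta_k .$$
If $c(n)T\varepsilon\ge1$, then (5.1) shows that $J$ is nonincreasing in $t$. Letting $i\to\infty$, we find that $K\cap\{P\le-t_0\}$ is a minimizer properly contained in $K$. This contradiction proves the second property.

Finally, suppose $\xi$ is a density point of $\{\xi':x(\xi')\in\Delta\}$ and belongs to that set. We have $x(\xi+\eta)=x+Q\eta+o(|\eta|)$ and $\rho_x\le0$ on $E$. So $D^2g(x)\le0$ on the range of $Q$, which forces $\operatorname{rank}Q\le m-1$. This proves the third property. ∎

**Reduction to the span.** Let $\Pi$ be the affine span of $E$, of dimension $n'+1$. By Lemma 5, $k'=n'-m\ge0$. By (G2), $D^2(g|_\Pi)\in\Gamma_{k'+2}$. By Lemma 4 and the choice of $K$, we have $K\subset\Pi\times\mathbb R$. Hence degeneracy means the same in $\Pi$ as in $\mathbb R^N$.

Federer's curvature measures do not depend on the ambient dimension. So for competitors in $\Pi$,
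$$R_k=b_1R^\Pi_{k'},\qquad R_{k-1}=b_2R^\Pi_{k'-1},$$
where $b_1,b_2>0$ are the values of $R_k,R_{k-1}$ on a unit ball of $\Pi$. The classical Alexandrov–Fenchel inequality for convex sets gives $b_1\ge b_2$.

We now work in $\Pi$ and drop the primes, allowing $k=0$. The number $m$ is unchanged, and Lemmas 3 and 5 remain valid. By (5.1) and minimality, there is $\lambda>0$ with
$$\lambda R_k(E)<1 \tag{5.2}$$
such that
$$\frac{I_k(E)-I_k(E_s)}m\le(\lambda+o(1))\,\frac{I_{k-1}(E)-I_{k-1}(E_s)}{m+1} \tag{5.3}$$
for all competitors $E_s$ with $I_k(E_s)\to I_k(E)$.

Now $\operatorname{Nor}_x$ contains no line when $x\notin\Delta$. Indeed, if $\pm\xi\in\operatorname{Nor}_x$, nondegeneracy forces the corresponding normals of $K$ to sum to zero. Then $a=0$ for both, and (4.1) puts $E$ in a hyperplane.

Consequently, near any $x_0\in\partial E\setminus\Delta$, the set $E$ is defined by a compact family of inequalities $f\le0$. Each $f$ has the form $ag+\text{affine}$, and $\partial_ef\le-c<0$ for one fixed direction $e$. So $E$ is locally the epigraph of a semiconvex function.

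Let $Z$ be the set of $x\in E\setminus\Delta$ for which some vector $\xi_0$ satisfies $\xi_0\cdot(y-x)\le-|y-x|^2$ on $E$.

**Lemma 6.** *Let $\mathcal C$ be a smooth convex body with positive curvature and support function $h_{\mathcal C}$, and put $\psi=-h_{\mathcal C}$. Let $Z'\subset Z$ be a Borel set such that $\psi>0$ on $\operatorname{Nor}_x\setminus\{0\}$ for all $x\in Z'$. Then*
$$\int_{\mathcal N|Z'}\psi\,d\Theta_{k+1}\le\lambda\int_{\mathcal N|Z'}\psi\,d\Theta_k .$$

*Proof.* We may assume that $Z'$ is compact and lies in one small epigraph chart.

*The competitors.* If $(x,\xi)$ is good and $x\in Z'$, then $\xi-\delta\xi_0\in\operatorname{Nor}_x$ for small $\delta>0$. By Lemma 3,
$$\xi\cdot(y-x)+a\rho_x(y)\le-\delta|y-x|^2\qquad(y\in E) \tag{5.4}$$
for some $a\in[0,a_0]$, where $a_0$ is fixed. For given $\delta$, let $\mathcal A$ be the compact set of triples $\alpha=(x,\xi,a)\in Z'\times\mathbb S^n\times[0,a_0]$ satisfying (5.4). Let $\Lambda_\delta\subset\mathcal N$ be its projection. As $\delta\downarrow0$, these sets exhaust $\mathcal N|Z'$ up to a null set.

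Put $x_t=x+tDh_{\mathcal C}(\xi)$ and
$$f_\alpha(y,t)=\xi\cdot(y-x_t)+a\rho_{x_t}(y),\qquad E_t=E\cap\bigcap_{\alpha\in\mathcal A}\{f_\alpha(\cdot,t)\le0\}.$$
Each $E_t$ is a competitor, and $E_0=E$. By (5.4), the constraint $f_\alpha$ can be active only within $O(\sqrt t)$ of $x$. For small $t$, all active constraints in the chart have $\partial_ef<0$. So $E_t$ has no degenerate points there, and is the epigraph of a function $U(\cdot,t)$, with $U$ jointly semiconvex.

*The variation formula.* For $j=k-1,k$ we claim that
$$I_j(E)-I_j(E_s)=(n-j)\int_0^s\!\!\int\beta_t\,d\Theta_{j+1}(E_t)\,dt. \tag{5.5}$$
Here $\beta_t(y,\xi)$ is a number such that $(\xi,\beta_t)$ is an outer normal of the space-time set $\{(y,t):y\in E_t\}$. It is unique almost everywhere for the measure in (5.5).

For smooth $U$ this is the usual first variation. In general, mollify $U$ and use (S). The right side becomes the integral of $\beta\,dt\wedge\omega_{j+1}$ over the graph of $\partial U$. The same approximation shows that the map forgetting $\beta$ pushes $dt\wedge\omega_{j+1}$ forward to $dt\,d\Theta_{j+1}(E_t)$. The fibres of this map are segments. At almost every point lying on a nontrivial fibre, the tangent space contains the fibre direction, so the form vanishes on it. This proves (5.5) and the uniqueness.

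*Upper bound.* Each space-time normal with $|\xi|=1$ is a nonnegative combination of gradients of active constraints, with bounded coefficients. The old constraints contribute vectors $(\xi',0)$ with $\xi'$ normal to $E$. As $t\to0$, the new ones contribute vectors tending to $(\xi',\psi(\xi'))$ with $\xi'\in\operatorname{Nor}_x$ and $x\in Z'$.

So $\beta_t\ge0$ for small $t$. Since $\psi$ is superadditive and nonnegative on these cones, the upper limit of $\beta_t$ along any sequence with $t\to0$ converging to $(x,\xi)$ is at most $\psi(\xi)\mathbf 1_{Z'}(x)$. Weak convergence gives
$$\limsup_{t\to0}\int\beta_t\,d\Theta_k(E_t)\le\int_{\mathcal N|Z'}\psi\,d\Theta_k. \tag{5.6}$$

*Lower bound.* We show that $x_t\in E_t$ for small $t$, uniformly on $\mathcal A$. First, $x_t\in E$, because $\mathcal C$ lies in the interior of the tangent cone of $E$ at each point of the compact set $Z'$.

Next take $\alpha,\alpha'\in\mathcal A$, and put $z=x'-x$ and $v=Dh_{\mathcal C}(\xi')-Dh_{\mathcal C}(\xi)$. Uniform convexity of $\mathcal C$ gives $\xi\cdot v\le-\gamma|v|^2$. By (5.4) and Taylor's formula,
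$$f_\alpha(x'_t,t)\le-\delta|z|^2-\gamma t|v|^2+Ct\big(|z|^2+|z||v|+t|v|^2\big)\le0$$
for small $t$, as required.

Thus the diffeomorphism $\Phi_t(x,\xi)=(x_t,\xi)$ maps $\Lambda_\delta$ into the normal bundle of $E_t$, and $\beta_t=\psi(\xi)$ almost everywhere on the image. Since $\Theta_{k+1}(E_t)\ge0$, its restriction to this image is given by integrating $|\omega_{k+1}|$. As $\Phi_t\to\mathrm{id}$ smoothly,
$$\liminf_{s\to0}\frac1s\int_0^s\!\!\int\beta_t\,d\Theta_{k+1}(E_t)\,dt\ge\int_{\Lambda_\delta}\psi\,d\Theta_{k+1}.$$
Combine this with (5.3), (5.5) and (5.6), and let $\delta\downarrow0$. ∎

**Lemma 7.** *$\Theta_{k+1}(Z')\le\lambda\Theta_k(Z')$ for every Borel set $Z'\subset Z$.*

*Proof.* Disintegrate both measures over $Z$ with respect to the projection of their sum. This gives fibre measures $\Theta_{k,x}$ and $\Theta_{k+1,x}$, concentrated on good normals. Apply Lemma 6 to a countable dense family of bodies $\mathcal C$. Since $\operatorname{Nor}_x$ contains no line, approximation gives, for almost every $x$,
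$$\int\psi\,d\Theta_{k+1,x}\le\lambda\int\psi\,d\Theta_{k,x} \tag{5.7}$$
whenever $\psi$ is a finite minimum of linear functions that are nonnegative on $\operatorname{Nor}_x$. By decreasing limits, (5.7) holds for every finite, nonnegative, concave, $1$-homogeneous $\psi$ on the relative interior of $\operatorname{Nor}_x$.

Fix such an $x$. If $\Theta_{k,x}=0$, a positive linear $\psi$ shows that $\Theta_{k+1,x}=0$. So assume $\Theta_{k,x}\ne0$. Then some good normal has $\iota\le k$ infinite curvatures.

Put $V=\operatorname{Nor}_x^\perp$ and $d=n-\dim V$. At a good normal, $\pi$ is locally constant along the span of $\operatorname{Nor}_x$, so $V_\xi\subset V$. In particular $d\le k$. Define
$$q(\xi)=\frac{k+1}m\sup\left\{\frac{S_{k+1-d}}{S_{k-d}}(M|_V):\ M\in\mathcal J(\xi),\ M|_V\in\overline\Gamma_{k+1-d}\right\}.$$
The form $aD^2g(x)$ from (4.1) competes in this supremum, so $q\ge0$. Since $\mathcal J(\xi)+\mathcal J(\xi')\subset\mathcal J(\xi+\xi')$, (G1) shows that $q$ is concave. It is also $1$-homogeneous.

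At a good normal, (4.3) and monotonicity show that the supremum is computed by taking $M=A$ on $V_\xi$ and letting the other eigenvalues tend to infinity. Thus $q=\infty$ if $\iota>k$. If $\iota\le k$, then $q$ is finite and $\sigma_{k+1}dS=q\,\sigma_kdS$.

Being concave and finite at one point of the relative interior, $q$ is finite on all of it. Hence $d\Theta_{k+1,x}=q\,d\Theta_{k,x}$. Taking $\psi=q$ in (5.7), we get
$$\int(q-\lambda)\,d\Theta_{k,x}\le\frac1\lambda\int q(q-\lambda)\,d\Theta_{k,x}\le0 .$$
Integrate over $x\in Z'$. ∎

## 6. The Gauss image of the minimizer

Rescale so that $\lambda=1$.

**Lemma 8.** $|\mathbb S^n|\le\Theta_{k+1}(Z)$.

*Proof.* Let $\Lambda$ be the set of good pairs $(x(\xi),\xi)$ with $\xi$ as in Lemma 5. It lies above $Z$ and projects injectively onto almost all of $\mathbb S^n$. Differentiating $\pi(x(\xi)+t\xi)=x(\xi)$ gives $A=Q^{-1}$. So on $\Lambda$ all curvatures are positive, and at most $k$ are infinite. By the area formula, $\Theta_n(\Lambda)=|\mathbb S^n|$. This settles the case $m=1$. Assume now that $m\ge2$, and put $p=k+2$.

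*Hessian measures.* For semiconvex $w$, let $\mu_j[w]$ be the weak limit of $\sigma_j(D^2w_\eta)\,dx$, where $w_\eta$ are the mollifications. By (S), it is obtained by integrating a fixed form over the graph of $\partial w$. This form has nonnegative density on the graph if $w$ is $j$-convex. Let $\mu(u,w)$ be the polarization of $\mu_p$ with $p-1$ entries $u$ and one entry $w$. For $p$-convex $u,w$ we have two facts.

**(H1)** If $w\le u$, then on $\{w=u\}$ both $\mu_p[w]$ and $\mu(u,w)$ are at most $\mu_p[u]$.

The first bound holds because $\partial w\subset\partial u$ on this set. The second follows by applying the first to $(1-a)u+aw$ and letting $a\downarrow0$.

**(H2)** If $\mu_p[w]\ge f\mu_p[u]$ with $f\ge0$, then $\mu(u,w)\ge f^{1/p}\mu_p[u]$.

This is the mixed Hessian inequality of Dinew and Lu [DL, Theorem 3.9] for bounded $p$-subharmonic functions, applied to $u(\operatorname{Re}z)$ and $w(\operatorname{Re}z)$ in $\mathbb C^N$. Their reference measure must vanish on $p$-polar sets. Ours does, being the Hessian measure of a bounded function.

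*The distance function.* Let $d=\operatorname{dist}(\cdot,E)$. Near any point of $Z$, the function $u=d+C_1d^2$ is semiconvex and $p$-convex for large $C_1$. Indeed, on $E$ it is supported from below by $0$. At $y\notin E$, take $x=\pi(y)$ and the corresponding $\xi,a$ in (4.1). Then $d$ is supported from below at $y$ by the distance to the smooth set defined by (4.1). The resulting support function for $u$ has Hessian
$$a(1+2C_1d)\big(D^2g(x)|_{\xi^\perp}+O(d)\big)\oplus2C_1 .$$
Since $a\le C$, this is bounded below and, by (G2), lies in $\overline\Gamma_p$ when $C_1$ is large and $d$ is small.

For $x\in\partial E$ we have $\partial u(x)=\operatorname{Nor}_x\cap\overline B_1$. Hence $\mu_{j+1}[u]=\Theta_j/N$ on $Z$, and Lemma 7 becomes
$$\mu_p[u]\le\mu_{p-1}[u]\quad\text{on }Z. \tag{6.1}$$

*Shifted curvatures.* We claim that for every $s>0$,
$$p\int_0^1\!\!\int_\Lambda\sigma^+_{k+1}(t\kappa-s)\,dS\,dt\le(1-s)_+^p\,\Theta_{k+1}(Z). \tag{6.2}$$
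Let $(x,\xi)\in\Lambda$ and $0<t<1$ satisfy $t\kappa-s\in\Gamma_{k+1}$. By (4.3) and (G2), there is a quadratic polynomial $P$ with
$$P(x)=0,\qquad DP(x)=t\xi,\qquad D^2P-s\in\overline\Gamma_p,$$
and with $P\le0$ on $E$ near $x$. Since $t<1$, also $P\le d$ near $x$. Let $\Lambda^i$ be the set of those $(x,\xi,t)$ for which $P$ can be chosen with $|D^2P|\le i$ and $P\le d$ on $B_{1/i}(x)$. By monotone convergence, it suffices to bound the integral over $\Lambda^i$.

Work in a ball of diameter less than $1/i$ on which $u$ is $p$-convex. Let $w$ be the supremum of all these polynomials $P$ with base point in the ball. Then $w\le u$, and $w'=w-s|x|^2/2$ is semiconvex and $p$-convex.

On $Z\cap\{w=u\}$, (G1) and (H1) give $\mu_p[w']\le\mu_p[w]\le\mu_p[u]$. So $\mu_p[w']=f\mu_p[u]$ there for some $f\ge0$. By (H2), (H1) and (6.1), on the same set,
$$f^{1/p}\mu_p[u]\le\mu(u,w')=\mu(u,w)-s\,\mu_{p-1}[u]\le(1-s)\,\mu_p[u].$$
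Therefore $\mu_p[w']\le(1-s)_+^p\,\Theta_{k+1}/N$ on $Z\cap\{w=u\}$.

The base points $x$ of $\Lambda^i$ in the ball lie in this set, and the graph of $\partial w'$ contains the points $(x,t\xi-sx)$. Along them the generalized Hessian of $w'$ has eigenvalues $(t\kappa-s,\infty)$. So they contribute $\frac pN\sigma_{k+1}(t\kappa-s)\,dS\,dt$ to $\mu_p[w']$, and the rest of the graph contributes nonnegatively. Summing over a countable partition of $Z$ into small Borel sets proves (6.2).

*Integration in $s$.* We have $\frac d{ds}\sigma_j(\kappa-s)=-j\sigma_{j-1}(\kappa-s)$, and $\sigma_j$ vanishes where the ray $\kappa-s$ leaves $\Gamma_j$. Hence
$$\sigma_j^+(\kappa)\le j\int_0^\infty\sigma^+_{j-1}(\kappa-s)\,ds .$$
For $j\ge k+2$ this remains valid on $\Lambda$ after multiplication by $dS$, because at most $k$ curvatures are infinite. Iterating,
$$t^n\sigma_n(\kappa)\le\frac{n!}{(k+1)!\,(m-2)!}\int_0^\infty s^{m-2}\sigma^+_{k+1}(t\kappa-s)\,ds .$$
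Integrate over $\Lambda\times(0,1)$ and use (6.2):
$$\frac{|\mathbb S^n|}{n+1}\le\frac{n!}{p!\,(m-2)!}\int_0^1s^{m-2}(1-s)^p\,ds\ \Theta_{k+1}(Z)=\frac{\Theta_{k+1}(Z)}{n+1}.\qquad∎$$

Lemmas 7 and 8 give $|\mathbb S^n|\le\Theta_k(Z)\le I_k(E)$, that is, $R_k(E)\ge1$. This contradicts (5.2). Hence $J\ge0$ on $\mathfrak K$.

## 7. Conclusion of the proofs

**Proof of Theorem A.** Apply $J\ge0$ to $\overline\Omega$ and let $\varepsilon\downarrow0$. This proves the inequality for strictly $(k+1)$-convex domains. A $(k+1)$-convex domain is a smooth limit of strictly $(k+1)$-convex ones, by running mean curvature flow for a short time [HS, §3]. So the inequality holds in general.

Suppose $R_k=R_{k-1}=R$. We argue as in [GL]. The open set $\Sigma_+=\{\kappa\in\Gamma_{k+1}\}$ meets every component of $\partial\Omega$. Small variations supported in $\Sigma_+$ preserve $(k+1)$-convexity, so the first variation gives $\sigma_{k+1}=\sigma_k/R$ there. By Newton's inequalities, $\sigma_j\ge R^{-j}$ on $\Sigma_+$ for $j\le k+1$. Thus $\Sigma_+$ is closed and equals $\partial\Omega$.

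Newton's inequality also gives $\sigma_k\ge\sigma_{k-1}/R$, with equality only at umbilic points. Since $I_k=I_{k-1}/R$, every boundary component is a sphere of radius $R$. The value of $I_k$ shows that there is only one. ∎

**Proof of Corollary C.** Let $\Omega'$ be given by Theorem B. Theorem A and the isoperimetric inequality give
$$\int_{\partial\Omega}\sigma_k^++\varepsilon\ge|\mathbb S^n|\,R_l(\Omega')^{n-k}\qquad(-1\le l<k).$$
In each of the three cases we have $R_l(\Omega')\ge R_l(\Omega)$ for a suitable $l$. In case 1, take $l=-1$ and use the inclusion $\Omega\subset\Omega'$. In case 2, take $l=0$ and use the definition of outward-minimizing. In case 3, take $l=k-1$ and use Lemma 1. Now let $\varepsilon\downarrow0$. In case 3 the domain is $k$-convex by (G2), so the other links of (1.1) follow from Theorem A.

Suppose equality holds in part 1, and put $R=R_{-1}$. Variations supported in the open set $\{\kappa\in\Gamma_k\}$ give $\sigma_{k+1}=R^{-k-1}$ there. As before, this set is closed, so it is a union of boundary components. By Ros's theorem [Ro], a closed embedded hypersurface with constant $\sigma_{k+1}$ is a sphere. So each of these components is a sphere of radius $R$, and equality allows only one. The outer boundary of every component of $\Omega$ has a point with positive curvatures, so $\Omega$ lies inside that sphere. Comparing volumes shows that $\Omega$ is the ball. ∎
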